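\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbf{R}}}
\def\C{{\mathbf{C}}}
\def\Q{{\mathbf{Q}}}
\def\F{{\mathbf{F}}}
\def\bK{{\overline{K}}}
\def\Alt{{\mathfrak{A}}}
\def\Sym{{\mathfrak{S}}}
\def\st{\mathop{\mathrm{st}}\nolimits}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\SO{{\mathrm{SO}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}[1][Proof]{{\em #1.}}{\hfill$\Box$\par\vspace{.1in}}
\begin{document}
\title{Kaplansky's problem on Rolle's theorem and a converse to the
B. and M. Shapiro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We solve a problem of Kaplansky by finding all fields over which the
derivative of every split polynomial splits. They are the algebraically
closed fields, the intersections of real closed fields, and the fields with
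two and four elements. Then we use this result to find all fields of
characteristic zero over which the B. and M. Shapiro conjecture is true.
\end{abstract}

Let $K$ be a field and $\bK$ its algebraic closure. A polynomial in $K[x]$
{\em splits} if it is a constant (possibly zero) or a product of linear
factors in $K[x]$. The field has {\em Rolle's property} if the derivative of
every split polynomial splits. Algebraically closed fields have this
property, and by Rolle's theorem so do real closed fields. Kaplansky
\cite[p.~30]{Kap} asked for a characterization of all such fields.

The problem was studied by Craven and Csordas \cite{CC} and by Craven
\cite{Cr}. The only finite fields with Rolle's property are $\F_2$ and $\F_4$
\cite{Cr,BR}, and no non-archimedean local field has it \cite{BS}. Borisov
\cite{Bor}, answering a question of Craven, proved that a polynomial over $\Q$
whose irrational roots are real and simple divides the derivative of a
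non-constant polynomial with rational roots. So the smallest field of
characteristic zero with Rolle's property is the field of totally real
algebraic numbers. A different question, in which $K$ is ordered and the
derivative of an arbitrary polynomial must have a root between any two roots
of this polynomial, was settled by Brown, Craven and Pelling \cite{BCP}.

In this paper we give the answer for all fields.

\begin{theorem}
A field $K$ has Rolle's property if and only if it is algebraically closed,
or is an intersection of real closed subfields of $\bK$, or is one of the
fields $\F_2$, $\F_4$.
\end{theorem}

Intersections of real closed fields are a well studied class \cite{Cr0}. They
are exactly the fields over which every symmetric matrix can be orthogonally
diagonalized \cite{MSV}. Thus for a formally real field, Rolle's property is
equivalent to the principal axis theorem.

In characteristic zero we prove a more precise statement, which treats each
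degree separately. A polynomial over $K$ is called {\em totally real} if it
splits over every real closure of $K$. When $K$ has no orderings, all
polynomials are totally real.

\begin{theorem}
For a field $K$ of characteristic zero and an integer $n\geq1$, the
following conditions are equivalent.

$({\mathrm D}_n)$ The derivative of every split polynomial of degree at most
$n+1$ splits.

$({\mathrm T}_n)$ Every totally real polynomial of degree at most $n$ splits.
\end{theorem}

The difficulty is that a totally real polynomial need not have a split
primitive. Over $\Q$ one can exploit multiple roots: any positive rational
numbers become, after clearing denominators, the residues of the logarithmic
derivative of a polynomial. A general field has too many positive elements for
this, and we use topology instead. A totally real extension of $K$ defines a
finite covering of the space of real places of $K$. By following the critical
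points of a real polynomial through collisions of three roots, we show that
Rolle's property makes all these coverings trivial. This allows us to choose a
generator of the extension whose minimal polynomial does have a split
primitive.

Our last result concerns the B. and M. Shapiro conjecture. Two rational
functions $g_1,g_2\in\bK(x)$ are {\em equivalent} if $g_1=\phi\circ g_2$ with
$\phi$ fractional linear. Eremenko and Gabrielov \cite{Ann,Elem} proved that a
complex rational function with only real critical points is equivalent to a
real one. Mukhin, Tarasov and Varchenko \cite{MTV} proved the full conjecture:
a finite-dimensional space of complex polynomials whose Wronskian has only real
roots has a basis of real polynomials. Faber and Thompson \cite{FT} and
Eberhart \cite{Eb} asked what happens over other fields. In characteristic
zero, a criterion for rational functions of degree three was found in
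\cite{FT}. It turns out that when all degrees are allowed, the conjecture holds
only where it is trivial or is a formal consequence of the real case.

\begin{theorem}
For a field $K$ of characteristic zero, the following conditions are
equivalent.

{\rm(a)} Every non-constant function in $\bK(x)$ whose critical points belong
to $K\cup\{\infty\}$ is equivalent to a function in $K(x)$.

{\rm(b)} Every finite-dimensional subspace of $\bK[x]$ whose Wronskian has all
its roots in $K$ has a basis in $K[x]$.

{\rm(c)} $K$ is algebraically closed or is an intersection of real closed
subfields of~$\bK$.
\end{theorem}

Theorems 1 and 2 are proved in Section 1, and Theorem 3 in Section 2. The basic
facts on ordered fields that we use can be found in \cite{BCR}. In particular,
a field has no orderings if and only if $-1$ is a sum of squares. In a field
which has orderings, an element that is positive in all of them is a sum of
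squares.

\section{Proof of the classification}

Rolle's theorem holds for polynomials over a real closed field, so the
derivative of a split polynomial is totally real. Hence $({\mathrm T}_n)$
implies $({\mathrm D}_n)$. We prove the converse by induction in subsections
1.1--1.4. As $({\mathrm T}_1)$ is trivial, we have to show for $n\geq2$ that
\begin{equation}\label{step}
({\mathrm D}_n)\ \mbox{ and }\ ({\mathrm T}_{n-1})\quad\mbox{imply}\quad
({\mathrm T}_n).
\end{equation}
Positive characteristic is treated in subsection 1.5.

\subsection{Primitives with two roots in the field}

We begin with an elementary computation of a discriminant, for which no novelty
is claimed; compare \cite{CC,Cr,FT}.

\begin{lemma}
Suppose that the characteristic of $K$ is not $2$, and that the derivative of
every split polynomial of degree $3$ (of degree $4$, if the characteristic is
$3$) splits. Then every sum of squares in $K$ is a square. If $K$ has no
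orderings, then every element of $K$ is a square.
\end{lemma}

\begin{proof}
Put $k=2$ in characteristic $3$, and $k=1$ otherwise, so that $k(k+2)\neq0$ in
$K$. The derivative of $(x^2-1)(x-c)^k$ is
$$(x-c)^{k-1}\left((k+2)x^2-2cx-k\right).$$
So $c^2+k(k+2)$ is a square for every $c\in K$. Taking $c=0$ we see that
$k(k+2)$ is a non-zero square, and it follows by scaling that every sum of two
squares is a square. If $K$ has no orderings, then $-1$ is a sum of squares,
and so is every $a=((a+1)/2)^2-((a-1)/2)^2$.
\end{proof}

Until subsection 1.5 the characteristic is zero. Let $f$ be a monic polynomial
of degree $n\geq2$, let $F$ be a primitive of $f$, and $s\in\Q$. Put
$m=\lfloor n/2\rfloor$, so that $1\leq m\leq n-1$. By Taylor's formula,
$$F(s+u)-F(s-u)=2u\,G_f(u^2),\quad\mbox{where}\quad
G_f(w)=\sum_{k=0}^m\frac{f^{(2k)}(s)}{(2k+1)!}\,w^k.$$
If $u\neq0$ and $G_f(u^2)=0$, then the primitive $F_{f,u}=F-F(s+u)$ of $f$
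factors as
\begin{equation}\label{factor}
F_{f,u}(x)=(x-s-u)(x-s+u)\,h(x),\qquad\deg h=n-1.
\end{equation}

This already proves (\ref{step}) when $K$ has no orderings. Indeed, given $f$,
choose $s$ so that $f(s)f''(s)\neq0$. Then $G_f$ is not constant and
$G_f(0)\neq0$. By $({\mathrm T}_{n-1})$ and Lemma 1, $G_f$ has a root $u^2$
with $u\in K$, $u\neq0$. The polynomial $h$ in (\ref{factor}) splits by
$({\mathrm T}_{n-1})$, and then $f=F_{f,u}'$ splits by $({\mathrm D}_n)$.

When $K$ has orderings, this argument requires $G_f$ and $h$ to be totally real
and a root of $G_f$ to be positive in all orderings. The next lemma gives an
open set of real polynomials for which such conditions hold.

\begin{lemma}
For every $n\geq2$ there exist $s\in\Q$ and a non-empty open set $\Omega$ of
monic real polynomials of degree $n$ with the following properties. If
$f\in\Omega$, then $G_f$ has degree $m$ and $m$ distinct positive roots, and
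$F_{f,u}$ has $n+1$ distinct real roots whenever $G_f(u^2)=0$.
\end{lemma}

\begin{proof}
For fixed $s$ these properties are preserved by small perturbations of $f$, so
one example is enough. Let $C$ be the Chebyshev polynomial defined by
$C(\cos\theta)=\cos(n+1)\theta$, and let $f$ be the monic polynomial
proportional to $C'$. Then $f^{(2m)}(s)$ equals $n!$ or $n!\,s$, so
$\deg G_f=m$ for $s\neq0$.

For $1\leq k\leq m$ put $\varphi_k=\pi k/(n+1)\in(0,\pi/2)$. For small $s>0$
define $\theta_k\in(0,\pi/2)$ and $u_k$ by
$$\cos\theta_k\cos\varphi_k=s,\qquad u_k=\sin\theta_k\sin\varphi_k.$$
Then $s\pm u_k=\cos(\theta_k\mp\varphi_k)$, and therefore
$$C(s+u_k)=C(s-u_k)=(-1)^k\cos(n+1)\theta_k.$$
As $s\to0$, we have $\theta_k\to\pi/2$ and $u_k\to\sin\varphi_k$. So for a
small rational $s>0$ the numbers $u_k$ are positive and distinct, and
$|\cos(n+1)\theta_k|<1$. Thus $u_1^2,\ldots,u_m^2$ are the roots of $G_f$. Each
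$F_{f,\pm u_k}$ is proportional to $C-c$ with $-1<c<1$, and such a polynomial
has $n+1$ distinct real roots.
\end{proof}

We fix these $s$ and $\Omega$. By Rolle's theorem, every polynomial in $\Omega$
has $n$ distinct real roots.

\subsection{Real places}

In subsections 1.2--1.4 the field $K$ has at least one ordering. We recall the
real holomorphy ring and the space of real places \cite{Du,Lam}, with proofs of
the few properties that we need.

For an ordering $\omega$, let $K_\omega$ be the corresponding real closure. An
element $a\in K_\omega$ is {\em finite} if $|a|$ is less than some integer. It
then has a {\em standard part}
$$\st_\omega a=\sup\{q\in\Q:q<a\}\in\R,$$
and $\st_\omega$ is a homomorphism from the ring of finite elements to $\R$
which preserves non-strict inequalities. Let $H$ be the ring of those elements
of $K$ that are finite in every ordering. Let $M$ be the set of homomorphisms
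$H\to\R$ obtained by restricting the $\st_\omega$, with the topology of
pointwise convergence. Different orderings may give the same point of $M$.

The set of all orderings is closed in $\{+,-\}^{K\backslash\{0\}}$, so it is
compact. For $a\in H$ the function $\omega\mapsto\st_\omega a$ is continuous:
$\st_\omega a>c$ means that $a>q$ for some rational $q>c$, and similarly for
the opposite inequality. Hence {\em $M$ is a compact Hausdorff space}. Each
$a\in H$ defines a continuous function $\lambda\mapsto\lambda(a)$ on $M$. These
functions form a ring which contains $\Q$ and separates points. By the
theorems of Stone--Weierstrass and Tietze,
\vspace{.1in}

\noindent
(i) {\em every continuous real function on a closed subset of $M$ is a uniform
limit of elements of $H$.}
\vspace{.1in}

If $f$ is a polynomial with coefficients in $H$ and $\lambda\in M$, we denote
by $f^\lambda$ the real polynomial obtained by applying $\lambda$ to the
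coefficients. Then
\vspace{.1in}

\noindent
(ii) {\em if $f\in H[x]$ has degree at most $k$, and every $f^\lambda$ has
degree $k$ and $k$ distinct real roots, then $f$ is totally real, and its roots
in every $K_\omega$ are finite. If the roots of every $f^\lambda$ are positive,
so are the roots of $f$ in every $K_\omega$.}
\vspace{.1in}

Indeed, let $\lambda$ be the restriction of $\st_\omega$. Choose rational
numbers $q_0<\ldots<q_k$, positive in the last case, at which $f^\lambda$ takes
non-zero values of alternating signs. The values $f(q_i)$ have the same signs
in $K_\omega$, so $f$ has a root in each of the $k$ intervals between them.

\begin{proposition}
Assume $({\mathrm D}_n)$ and $({\mathrm T}_{n-1})$, where $n\geq2$. If
$f\in H[x]$ is monic of degree $n$, and $f^\lambda\in\Omega$ for all
$\lambda\in M$, then $f$ splits.
\end{proposition}

\begin{proof}
The polynomial $G_f$ has coefficients in $H$, and
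$(G_f)^\lambda=G_{f^\lambda}$. By Lemma~2, (ii) and $({\mathrm T}_{n-1})$, it
has a root in $K$ which is finite and positive in every ordering. This root is
a sum of squares, so by Lemma 1 it equals $u^2$, where $u\in H$ and $u\neq0$.

Now $F_{f,u}\in H[x]$, and for every $\lambda$ we have
$$(F_{f,u})^\lambda=F_{f^\lambda,\lambda(u)}\quad\mbox{and}\quad
G_{f^\lambda}(\lambda(u)^2)=0.$$
By Lemma 2 and (ii), $F_{f,u}$ is totally real. So its factor $h$ in
(\ref{factor}) is totally real, and splits by $({\mathrm T}_{n-1})$. Thus
$F_{f,u}$ splits, and its derivative $f$ splits by $({\mathrm D}_n)$.
\end{proof}

\subsection{Triple collisions}

We denote the symmetric and alternating groups by $\Sym_n$ and $\Alt_n$. A
{\em principal covering} with a finite group $\Gamma$ is a locally trivial
principal $\Gamma$-bundle, with $\Gamma$ acting on the right. Neither its base
nor its total space has to be connected. It is trivial if and only if it has a
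continuous section. Our goal here is

\begin{proposition}
Assume $({\mathrm D}_n)$. Then every principal covering of $M$ with group
$\Alt_n$ is trivial.
\end{proposition}

We may suppose that $n\geq3$. First we construct one particular covering with
this group. Put
$$P_{y,r}(x)=(x-y)(x-y-r)(x-y+r)\,Q(x),\qquad Q(x)=\prod_{j=1}^{n-2}(x-j).$$
This is a polynomial of degree $n+1$. We let $(y,r)$ vary in the punctured
plane
$$U=\R^2\backslash\{(1,0),\ldots,(n-2,0)\}.$$
The punctures divide the axis $r=0$ into open intervals $I_0,\ldots,I_{n-2}$,
numbered from left to right.

The critical points $c_1\leq\ldots\leq c_n$ of $P_{y,r}$ are real and depend
continuously on $(y,r)$. By Rolle's theorem, a polynomial with only real roots
can have a multiple critical point only at a root of multiplicity at least
three. So the $c_i$ are distinct when $r\neq0$. On $I_j$ the only coincidence
is $c_{j+1}=c_{j+2}=y$. To separate these two points we introduce a second
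coordinate. For $r\neq0$ put
$$z_i=\left(c_i,\xi(c_i,y,r)\right)\in\R^2,\qquad\mbox{where}\quad
\xi(x,y,r)=\frac{r(x-y)}{(x-y)^2+r^2}.$$

Let $(y,r)$ tend to $(y_0,0)\in I_j$, with $r\neq0$. For $i\neq j+1,j+2$ the
second coordinate of $z_i$ tends to $0$. The two remaining critical points
satisfy
$$y-|r|<c_{j+1}<y<c_{j+2}<y+|r|.$$
Write either of them as $c=y+\tau r$, where $|\tau|<1$. Then
\begin{equation}\label{tau}
(3\tau^2-1)\,Q(c)+r\tau(\tau^2-1)\,Q'(c)=0\quad\mbox{and}\quad
\xi(c,y,r)=\frac{\tau}{1+\tau^2}.
\end{equation}
The first of these equations is $P_{y,r}'(c)/r^2=0$. As $Q(y_0)\neq0$, it gives
$\tau^2\to1/3$, and therefore
\begin{equation}\label{limits}
z_{j+1}\to(y_0,\mp\sqrt3/4),\qquad z_{j+2}\to(y_0,\pm\sqrt3/4)
\qquad\mbox{as}\quad r\to\pm0.
\end{equation}
So the unordered set $\{z_1,\ldots,z_n\}$ extends to a continuous family
$Z(p)$, $p\in U$, of sets of $n$ {\em distinct} points in the plane. For
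$p=(y,0)$ it consists of the two points $(y,\pm\sqrt3/4)$ and the $n-2$ points
$(c_i,0)$ with $c_i\neq y$.

The enumerations of the sets $Z(p)$ form a principal covering
$\widetilde E\to U$ with group $\Sym_n$. The enumeration $(z_1,\ldots,z_n)$ is a
section of it over each of the half-planes $r>0$ and $r<0$. By (\ref{limits}),
the boundary values of these two sections on $I_j$ differ by the transposition
$(j+1,j+2)$. The fundamental group of $U$, with base point in the upper
half-plane, is generated by the loops which go down through $I_{j-1}$ and
return through $I_j$, for $1\leq j\leq n-2$. The monodromy of such a loop is a
cycle of length three on $j,j+1,j+2$. These cycles generate $\Alt_n$. We
conclude that $\widetilde E$ has two components, which are interchanged by every
transposition. Let $E$ be one of them. Then $E\to U$ is a {\em path connected}
principal covering with group~$\Alt_n$.

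\begin{lemma}
Assume $({\mathrm D}_n)$, and let $N\subset M$ be closed. Then every continuous
map $\psi:N\to U$ lifts to $E$.
\end{lemma}

\begin{proof}
The existence of a lift depends only on the homotopy class of $\psi$. As $N$ is
compact and $U$ is open, every map sufficiently close to $\psi$ is homotopic to
it. So by (i) we may suppose that $\psi(\lambda)=(\lambda(y),\lambda(r))$ with
$y,r\in H$. We may also suppose that $r\neq0$ in $K$, replacing $r$ by a small
rational number otherwise.

The polynomial $P_{y,r}\in H[x]$ splits, so by $({\mathrm D}_n)$
$$P'_{y,r}(x)=(n+1)(x-\gamma_1)\ldots(x-\gamma_n),\qquad\gamma_i\in K.$$
In every ordering the $\gamma_i$ lie between the least and the greatest roots
of $P_{y,r}$, and the elements $\xi_i=\xi(\gamma_i,y,r)$ satisfy
$|\xi_i|\leq1/2$. So $\gamma_i,\xi_i\in H$, and we obtain continuous maps
$$w_i:N\to\R^2,\qquad w_i(\lambda)=(\lambda(\gamma_i),\lambda(\xi_i)).$$

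We claim that $w_1(\lambda),\ldots,w_n(\lambda)$ is an enumeration of
$Z(\psi(\lambda))$. The numbers $\lambda(\gamma_i)$ are the critical points of
$P_{\psi(\lambda)}$, listed with multiplicities. Moreover,
$$\lambda(\xi_i)=\xi(\lambda(\gamma_i),\lambda(y),\lambda(r)),$$
unless $\lambda(r)=0$ and $\lambda(\gamma_i)=\lambda(y)$. So we only have to
consider the case $\lambda(r)=0$ and the two indices $i$ for which
$\lambda(\gamma_i)=\lambda(y)$. Choose an ordering $\omega$ which gives
$\lambda$. By Rolle's theorem in $K_\omega$, the polynomial $P_{y,r}$ has a
critical point $y+\tau r$ with $0<\tau<1$, and another one with $-1<\tau<0$.
Both have standard part $\lambda(y)$, so they are the two points $\gamma_i$ in
question. They satisfy (\ref{tau}). Taking standard parts and using
$Q(\lambda(y))\neq0$, we get $\st_\omega\tau=\pm1/\sqrt3$ and
$\lambda(\xi_i)=\pm\sqrt3/4$, with each sign occurring once. This proves the
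claim.

So $(w_1,\ldots,w_n)$ is a lift of $\psi$ to $\widetilde E$. The subset of $N$
where this lift does not belong to $E$ is open and closed. Interchanging $w_1$
and $w_2$ on this subset, we obtain a lift to $E$.
\end{proof}

\begin{proof}[Proof of Proposition 2]
Let $B\to M$ be a principal covering with group $\Alt_n$. We show by induction
on $k$ that $B$ is trivial over every closed set $N$ contained in a union of
$k$ open sets $V_1,\ldots,V_k$, over each of which $B$ is trivial. This is
enough, because $M$ is compact. The case $k=1$ is clear.

Let $k\geq2$ and $V=V_1\cup\ldots\cup V_{k-1}$. By Urysohn's lemma there is a
continuous function $t:N\to[0,2]$ equal to $0$ on $N\backslash V_k$ and to $2$
on $N\backslash V$. Put
$$N_0=\{t<1\},\qquad N_1=\{t>0\}.$$
These sets are open in $N$ and cover it. The closed set $\{t\leq1\}$ is
contained in $V$, so by the induction hypothesis $B$ has a section $b_0$ over
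$N_0$. As $N_1\subset V_k$, it has a section $b_1$ over $N_1$. On
$N_0\cap N_1$ we have $b_0=b_1g$, where $g$ is a locally constant function with
values in $\Alt_n$.

Fix a point $e\in E$. For every $a\in\Alt_n$ choose a path $\ell_a:[0,1]\to E$
from $e$ to $ea$. For $\lambda\in N_0\cap N_1$ put
$$\varepsilon_0(\lambda)=\ell_{g(\lambda)}(t(\lambda)),\qquad
\varepsilon_1(\lambda)=\varepsilon_0(\lambda)\,g(\lambda)^{-1}.$$
Put $\varepsilon_0=e$ where $t=0$, and $\varepsilon_1=e$ where $t\geq1$. Since
there are finitely many paths $\ell_a$, the maps $\varepsilon_i:N_i\to E$ are
continuous. Their projections to $U$ agree on $N_0\cap N_1$, and thus define a
continuous map $\psi:N\to U$. Now $\varepsilon_0$ and $\varepsilon_1$ are
sections of the induced covering $\psi^*E$, and
$\varepsilon_0=\varepsilon_1g$. So $\psi^*E$ and the restriction of $B$ to $N$
have the same transition function, and are isomorphic. By Lemma 3, $\psi^*E$ is
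trivial.
\end{proof}

\subsection{Completion of the proof in characteristic zero}

Assume $({\mathrm D}_n)$ and $({\mathrm T}_{n-1})$, and suppose that some
totally real polynomial of degree $n$ does not split. By
$({\mathrm T}_{n-1})$ it is irreducible. So it defines an extension $L$ of
degree $n$ which has, for every ordering $\omega$, exactly $n$ embeddings
$\sigma_1,\ldots,\sigma_n$ into $K_\omega$ over $K$.

For $a\in L$, $a\neq0$, the trace $\Tr(a^2)=\sum\sigma_j(a)^2$ is positive in
every ordering, so it is a non-zero square in $K$ by Lemma 1. Therefore $L$ has
a basis $e_1,\ldots,e_n$ with $\Tr(e_ie_k)=\delta_{ik}$. (This use of the trace
form is standard in the theory of symmetric matrices over fields, compare
\cite{MSV}.) Then $(\sigma_j(e_i))$ is an orthogonal matrix over $K_\omega$. Its
entries are finite, and the vectors
$$v_j=\left(\st_\omega\sigma_j(e_1),\ldots,\st_\omega\sigma_j(e_n)\right),
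\qquad1\leq j\leq n,$$
form an orthonormal basis of $\R^n$.

Let $\Phi(x,u)\in K[x,u_1,\ldots,u_n]$ be the characteristic polynomial of
multiplication by $u_1e_1+\ldots+u_ne_n$ in $L$. Over $K_\omega$ we have
\begin{equation}\label{norm}
\Phi(x,u)=\prod_{j=1}^n\Bigl(x-\sum_{i=1}^nu_i\sigma_j(e_i)\Bigr).
\end{equation}
So the coefficients of $\Phi$ belong to $H$. If $\omega$ gives the point
$\lambda\in M$, then
\begin{equation}\label{frame}
\Phi^\lambda(x,u)=\prod_{j=1}^n\left(x-\langle u,v_j\rangle\right).
\end{equation}
Renumbering the embeddings, we can make the basis $(v_1,\ldots,v_n)$ positively
oriented, that is, a point of $\SO(n)$.

The right hand side of (\ref{frame}) defines a continuous map from $\SO(n)$ to
a space of polynomials. By unique factorization, the fibers of this map are the
orbits of $\Alt_n$, which acts freely by permuting the $v_j$. So it identifies
the compact space $\SO(n)/\Alt_n$ with its image, and
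$\lambda\mapsto\Phi^\lambda$ becomes a continuous map $M\to\SO(n)/\Alt_n$. By
Proposition 2, this map lifts to $\SO(n)$. In other words, (\ref{frame}) holds
with an orthonormal basis $v_1(\lambda),\ldots,v_n(\lambda)$ which {\em depends
continuously on $\lambda\in M$}.

Choose a polynomial $(x-\zeta_1)\ldots(x-\zeta_n)\in\Omega$; the $\zeta_j$ are
real. By (i) there is a vector $b\in H^n$ such that $\lambda(b)$ is as close as
we wish to
$$\zeta_1v_1(\lambda)+\ldots+\zeta_nv_n(\lambda),$$
uniformly on $M$. Then $\langle\lambda(b),v_j(\lambda)\rangle$ is uniformly
close to $\zeta_j$. So by (\ref{frame}) we can arrange that the polynomial
$f(x)=\Phi(x,b)\in H[x]$ satisfies $f^\lambda\in\Omega$ for all $\lambda$. By
Proposition 1, $f$ splits. But $f$ is the characteristic polynomial of the
element $\beta=\sum b_ie_i$ of the field $L$. Hence $\beta\in K$ and
$f=(x-\beta)^n$. This is impossible, because the polynomials in $\Omega$ have
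simple roots. This proves (\ref{step}) and Theorem 2.
\vspace{.1in}

Theorem 1 in characteristic zero follows. By Theorem 2, Rolle's property means
that all totally real polynomials split. If $K$ has no orderings, this says
that $K=\bK$. Otherwise, consider all real closed fields between $K$ and $\bK$.
They are the real closures of $K$ in $\bK$, and they are permuted by the Galois
group of $\bK$ over $K$. So their intersection consists of the elements whose
minimal polynomials are totally real. Thus Rolle's property holds exactly when
this intersection is $K$.
\vspace{.1in}

{\em Remark.} Theorem 2 shows that $({\mathrm D}_{n-1})$ implies
$({\mathrm D}_n)$ for all fields of characteristic zero if and only if $n=4$.
Indeed, a non-trivial subgroup of $\Sym_4$ has a subgroup of index $2$ or $3$,
so $({\mathrm T}_3)$ implies $({\mathrm T}_4)$. For $n\neq4$, let $\Gamma$ be
the simple group $\Alt_n$ (or $\Sym_2$ if $n=2$). Take a maximal algebraic
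extension $K$ of $\C(t_1,\ldots,t_n)^\Gamma$ over which $f=\prod(x-t_i)$ still
has Galois group $\Gamma$. Then $f$ splits in every proper Galois extension of
$K$, so such an extension has degree at least $|\Gamma|>(n-1)!$. Hence $K$
satisfies $({\mathrm T}_{n-1})$ but not $({\mathrm T}_n)$.

\subsection{Positive characteristic}

That $\F_2$ and $\F_4$ have Rolle's property is known \cite{Cr,BR} and easy to
check. A non-zero split polynomial over either field has the form $q^2h$, where
$q$ splits and $\deg h\leq4$. Its derivative is $q^2h'$, and $h'=ax^2+b$ is the
square of a polynomial of degree at most one. So Theorem 1 will follow from

\begin{proposition}
A field $K\neq\F_2,\F_4$ of positive characteristic with Rolle's property is
algebraically closed.
\end{proposition}

\begin{proof}
Suppose not, and let $L$ be a proper finite extension of $K$ of the least
possible degree $n\geq2$. Then all polynomials of degree less than $n$ split,
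and every element of $L\backslash K$ generates $L$. We will find a split
polynomial $P$ which has a simple root, and whose derivative is divisible by an
irreducible polynomial $f$ of degree $n$. Then $P'\neq0$ and $P'$ does not
split, a contradiction. We denote by $W$ the space of polynomials of degree
less than $n$.
\vspace{.1in}

{\em Case 1: the characteristic is odd.} By Lemma 1 all elements of $K$ are
squares. So $K$ is infinite, and $x^d+t$ splits whenever $t\in K$ and $d$ is a
power of $2$. Choose such $d\geq n$ with $d+1\neq0$ in $K$. This is possible
because $d+1$ and $2d+1$ cannot both vanish in $K$.

For a monic polynomial $f$ of degree $n$, let $\Delta_f(t)$ be the determinant
of the linear map
\begin{equation}\label{pencil}
W\to W,\qquad g\mapsto\left((x^d+t)\,g\right)'\bmod f.
\end{equation}
The coefficients of $\Delta_f$ are polynomials in those of $f$. The coefficient
of $t^n$ is the determinant of $g\mapsto g'$, which is zero. So $\Delta_f$
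splits when $f\in K[x]$. It is enough to find an irreducible $f$ and a non-zero
$t\in K$ with $\Delta_f(t)=0$. Indeed, we can then take $P=(x^d+t)g$ with
$g\neq0$ in the kernel of (\ref{pencil}). This $P$ splits, and it has a simple
root because $x^d+t$ has $d>\deg g$ distinct roots.

If $L$ is inseparable, let $f$ be the minimal polynomial of a generator of $L$.
Then $f'=0$, so differentiation induces a linear operator on $K[x]/(f)$. This
operator annihilates $1$, and (\ref{pencil}) factors through it. So
$\Delta_f=0$ identically, and we take $t=1$.

If $L$ is separable, consider first a monic divisor $f_0\in\bK[x]$ of $x^d-1$
of degree $n$. Modulo $f_0$, multiplication by $x$ is invertible, and
$$x\left((x^d+t)\,g\right)'\equiv d\,g+(1+t)\,xg'.$$
The operator on the right is diagonal in the basis of monomials. Therefore
$$\Delta_{f_0}(t)=c\prod_{j=0}^{n-1}\left(d+j(1+t)\right),\qquad c\neq0.$$
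This polynomial is not zero, and it has the non-zero root $t=-d-1$. So it has
at least two non-zero coefficients. It follows that $\Delta_f$ has at least two
non-zero coefficients for all $f$ in a non-empty Zariski open set $\mathcal O$.

Now take any basis $e_1,\ldots,e_n$ of $L$. Formula (\ref{norm}) holds with the
$n$ embeddings $\sigma_j:L\to\bK$, and the matrix $(\sigma_j(e_i))$ is
invertible. So $\Phi(x,u)$ runs over all monic polynomials of degree $n$ as $u$
runs over $\bK^n$. Since $K$ is infinite, there is $b\in K^n$ such that
$f=\Phi(x,b)$ belongs to $\mathcal O$ and $\sum b_ie_i\notin K$. This $f$ is
irreducible. The split polynomial $\Delta_f$ has at least two non-zero
coefficients, so it has a non-zero root in $K$, as required.
\vspace{.1in}

{\em Case 2: the characteristic is $2$.} The derivative of $x(x+1)(x+c)$ is
$x^2+c$, so $K$ is perfect. Choose $a\in K$ with $a^4\neq a$, and put
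$b=a^2+a$. Then $b\neq0,1$, and
$$\left(x(x+1)(x+a)(x+a+1)(x+c)\right)'=x^4+(1+b)x^2+bc.$$
This polynomial splits for every $c\in K$. Substituting $x^2=(1+b)y$, we see
that the map $y\mapsto y^2+y$ is surjective on $K$. Let $A$ be any iterate of
the polynomial $x^2+x$. Then $A'=1$, and $A+t$ splits and has simple roots for
every $t\in K$. In particular, $K$ is infinite. We fix an iterate with
$\deg A>2n-2$, and a monic polynomial $h$ of degree $n-1$ with distinct roots
in $K$.

Let $f$ be the minimal polynomial of a generator $\alpha$ of $L$. As $K$ is
perfect, $\alpha^2\notin K$, so $\alpha^2$ also has degree $n$. This means that
\begin{equation}\label{even}
\mbox{$f$ divides no non-zero element of $K[x^2]$ of degree at most $2n-2$.}
\end{equation}
Define linear maps $\Lambda_0,\Lambda_1:W\to W$ by
$$\Lambda_0g=(Ahg)'\bmod f,\qquad\Lambda_1g=(hg)'\bmod f.$$
For $g\in W$, the polynomial $(hg)'$ belongs to $K[x^2]$ and has degree at most
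$2n-4$. If $\Lambda_1g=0$, then $(hg)'=0$ by (\ref{even}), so $g$ vanishes at
the roots of $h$ and is proportional to $h$. As $(h^2)'=0$, the kernel of
$\Lambda_1$ is spanned by $h$. Next, $\Lambda_0h=h^2\bmod f$ does not belong to
the image of $\Lambda_1$. This follows from (\ref{even}), since $h^2-(hg)'$ is
an element of $K[x^2]$ of degree exactly $2n-2$.

Apply $\Lambda_0+t\Lambda_1$ to the basis $h,1,x,\ldots,x^{n-2}$. The image of
$h$ does not depend on $t$, and we have just shown that the vectors
$$\Lambda_0h,\ \Lambda_11,\ \Lambda_1x,\ \ldots,\ \Lambda_1x^{n-2}$$
are linearly independent. So $\det(\Lambda_0+t\Lambda_1)$ has degree exactly
$n-1$ in $t$, and hence has a root $t\in K$. Take $g\neq0$ with
$(\Lambda_0+t\Lambda_1)g=0$, and put $P=(A+t)hg$. Then $P$ splits and $f$
divides $P'$. Finally, $P$ has a simple root because $\deg A>\deg(hg)$.
\end{proof}

This proves Theorem 1. It also determines the closure of any field under taking
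critical points of split polynomials, which was found in \cite{Cr} for finite
fields and in \cite{Bor} for $\Q$.
\vspace{.1in}

\noindent
{\bf Corollary.} {\em Let $K\neq\F_2,\F_4$. The smallest subfield of $\bK$
which contains $K$ and has Rolle's property is the field of all elements
totally real over $K$ if $K$ has an ordering, and is $\bK$ otherwise.}

\section{The Shapiro conjecture over other fields}

Here we prove Theorem 3. Suppose first that (c) holds. Condition (b) is trivial
if $K=\bK$, so let $K$ be an intersection of real closed fields $R\subset\bK$.
For each of them $\bK=R(\sqrt{-1})$. When the dimension of the space and a
bound for the degrees are fixed, the theorem of \cite{MTV} stated before
Theorem 3 is a first order statement about $\R$. By Tarski's principle
\cite[Ch.~5]{BCR} it holds over $R$. So a subspace of $\bK[x]$ whose Wronskian
has all its roots in $K$ has a basis in $R[x]$. Then its unique basis in reduced
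echelon form also lies in $R[x]$. This is true for each $R$, so this basis lies
in $K[x]$, which proves (b).

To deduce (a) from (b), write a rational function as $f_1/f_2$ with coprime
polynomials $f_1,f_2$. The roots of their Wronskian are the finite critical
points of $f_1/f_2$, and a change of basis in their span replaces $f_1/f_2$ by
an equivalent function. Thus the implication from (c) to (a) needs only
two-dimensional spaces, that is, the theorem of \cite{Ann,Elem}.

It remains to deduce (c) from (a). By Theorem 1 it is enough to show that (a)
implies Rolle's property. We use the representation of a rational function with
Wronskian $A$ as $\int Ay^{-2}$, where the roots of the polynomial $y$ are
chosen to make all residues vanish \cite{SV}, \cite[Section 2.2]{Elem}. We need
it only for $y$ of degree one.

Let $A\in K[x]$ be a split polynomial of degree $d\geq2$, and let $t\in\bK$ be
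a root of $A'$. We have to prove that $t\in K$, so we may suppose that
$A(t)\neq0$. The residue of $A(x)/(x-t)^2$ at $t$ is $A'(t)=0$. Hence
$$g(x)=\int\frac{A(x)\,dx}{(x-t)^2}=-\frac{A(t)}{x-t}+q(x),$$
where $q$ is a polynomial of degree $d-1\geq1$. The pole $t$ is simple, so the
finite critical points of $g$ are the roots of $A$, and they belong to $K$. By
(a), $g$ is equivalent to a function $g_1\in K(x)$. Equivalent functions have
the same fibers, so
$$g_1^{-1}(g_1(\infty))=g^{-1}(\infty)=\{t,\infty\}.$$
The set on the left is invariant under the Galois group of $\bK$ over $K$.
Therefore $t\in K$. This proves Theorem 3.
\vspace{.1in}

{\em Remark.} The function $g$ has degree $d$. So by Theorem 2, if (a) holds
for functions of degree at most $d$, then all totally real polynomials of
degree less than $d$ split over $K$. For $d=3$ this says that every sum of
squares is a square. By the proof of Lemma 1, this is the same as the condition
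found in \cite{FT}, that $c^2+3$ is a square for all $c\in K$.

\end{document}
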